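# Stability of wave trains under wavenumber offsets and bounded perturbations, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a diffusively spectrally stable wave train of a reaction–diffusion system on $\mathbb R^d$ is stable for all time under every phase modulation with small gradient, combined with any small bounded perturbation. The modulation may grow linearly. For $d=1$ this settles the problem of stability under small wavenumber offsets. For $d\ge2$ it proves the conjectured stability of planar wave trains under bounded perturbations. We also justify the Whitham equation for all time, past the formation of shocks.

## 1. Introduction

Consider
$$u_t=D\Delta u+f(u),\qquad x\in\mathbb R^d,\quad u\in\mathbb R^n,\tag{1.1}$$
with $D$ symmetric positive definite and $f$ smooth. Let $\bar u(x_1-c_0t)$ be a nonconstant periodic traveling wave, rescaled to have period $1$, and put $L=D\Delta+c_0\partial_1+f'(\bar u)$. For $\zeta\in\mathbb C^d$, let $L(\zeta)=e^{-\zeta\cdot x}Le^{\zeta\cdot x}$ act on $1$-periodic functions of $x_1$. We assume only the standard diffusive spectral stability condition:

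**(S)** For some $\theta>0$, $\operatorname{Re}\sigma(L(i\xi))\le-\theta|\xi|^2$ for all $\xi\in[-\pi,\pi]\times\mathbb R^{d-1}$. The only eigenvalue of $L(0)$ on the imaginary axis is $0$, and it is algebraically simple.

The wave then belongs to a locally unique family $\phi(k\cdot x-\omega(k)t;k)$, with $k$ near $e_1$. The critical Bloch eigenvalue of the wave with wave vector $k$ has real part $-\xi\cdot\mathcal B(k)\xi+O(|\xi|^4)$, where $\mathcal B(k)$ is symmetric positive definite. Formally, the phase of a modulated wave obeys the phase diffusion equation
$$\Theta_t+\omega(\nabla\Theta)=\mathcal B(\nabla\Theta):\nabla^2\Theta,\tag{1.2}$$
and, to leading order, the Whitham equation
$$\Theta_t+\omega(\nabla\Theta)=0.\tag{1.3}$$

### Previous results

Write the initial data as $\bar u(x_1+\gamma_0(x))$ plus a small perturbation.

*One dimension.* The theory for localized perturbations goes back to Schneider [Sch]. Small phase offsets were treated in [SSSU, JNRZ], pointwise bounds were obtained by Jung and Zumbrun [JZ], and large phase offsets were treated in [IS]. De Rijk [dR] allowed arbitrary small perturbations in $C_{\rm ub}$, the bounded uniformly continuous functions.

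The strongest result I know is due to Alexopoulos and de Rijk [AdR]. It allows any *bounded* $\gamma_0$ whose derivative is small in terms of $\|\gamma_0\|_\infty$. This excludes wavenumber offsets, where $\gamma_0'$ has different limits at $\pm\infty$. That case was raised in [SSSU, §1, case (c)] and is stated as open in [AdR, Remark 1.1]. Results were available for the real Ginzburg–Landau equation [BK, GM], and for the weak shock profiles constructed in [DSSS]. Equation (1.3) was justified in [DSSS] on finite slow-time intervals, before shocks form.

*Higher dimensions.* De Rijk and Sandstede [dRS] treated perturbations in $\mathbb R^2$ that decay away from a line. Melinand and Rodrigues [MR] treated doubly periodic patterns with $\Delta\gamma_0\in L^1$. Stability of planar wave trains under $C_{\rm ub}$ perturbations was conjectured in [dR, §6.5]. De Rijk and van Winden [dRvW] proved the analogue for fronts, as a step toward that conjecture.

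### New results

Say that a function $g$ has **type $(M,E)$** on a set if
$$|g(x)-g(x')|\le M|x-x'|+E$$
for all $x,x'$ in that set. The set is $\mathbb R^d$ unless another is named.

**Theorem 1.** Assume (S), with $d\ge1$. There are $\varepsilon_*,C>0$ with the following property. Let $u_0\in C_{\rm ub}$, let $\gamma_0$ be Lipschitz, put $\Theta_0=x_1+\gamma_0$, and suppose
$$\varepsilon_0:=\|u_0-\bar u(\Theta_0)\|_\infty+\|\nabla\gamma_0\|_\infty\le\varepsilon_*.$$
Then the solution of (1.1) with data $u_0$ is global. There is a phase $\Theta$ with $\Theta(0)=\Theta_0$ such that, whenever $\gamma_0$ has type $(M,E)$, for all $t\ge0$,
$$\|u(t)-\bar u(\Theta(t))\|_\infty+\|\nabla\Theta(t)-e_1\|_\infty\le C\Big(M+\frac{E+\varepsilon_0}{\sqrt{1+t}}\Big),\tag{1.4}$$
$$\|\Theta(t)-\Theta^{\rm D}(t)\|_\infty\le C\big(Mt^{3/7}+E+\varepsilon_0\big),\tag{1.5}$$
$$\|\Theta(t)-\Theta^{\rm W}(t)\|_\infty\le C\varepsilon_0\sqrt{1+t}.\tag{1.6}$$
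Here $\Theta^{\rm D}$ solves (1.2) and $\Theta^{\rm W}$ is the viscosity solution of (1.3), both with data $\Theta_0$.

Every admissible $\gamma_0$ has type $(\varepsilon_0,0)$, so the left side of (1.4) is always at most $C\varepsilon_0$. This is stability under wavenumber offsets, and it needs no condition on $\omega''$. For bounded $\gamma_0$, (1.4) gives decay like $t^{-1/2}$, with a smallness threshold independent of $\|\gamma_0\|_\infty$. Taking $\gamma_0=0$ in (1.4) and (1.5) proves the conjecture.

**Corollary 2.** In every dimension, if $\varepsilon_0=\|u_0-\bar u\|_\infty\le\varepsilon_*$, then
$$\|u(t)-\bar u(x_1-c_0t)\|_\infty\le C\varepsilon_0,\qquad\|u(t)-\bar u(\Theta(t))\|_\infty\le C\varepsilon_0(1+t)^{-1/2}.$$

The next theorem identifies the pattern that a wavenumber offset produces.

**Theorem 3.** In Theorem 1, let $d=1$ and let $\Theta_0(x)-k_\pm x$ be bounded on $\pm x>0$. Let $k_*(x/t)$ be the entropy solution of $k_t+\omega(k)_x=0$ with Riemann data $k_\pm$, and set $k_*(\pm\infty)=k_\pm$. Suppose $t_j\to\infty$ and $x_j/t_j\to\xi\in[-\infty,\infty]$, where $k_*$ is continuous at $\xi$. Then, with $k=k_*(\xi)$, for every $R>0$,
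$$\inf_{s\in\mathbb R}\ \sup_{|x|\le R}|u(x_j+x,t_j)-\phi(kx+s;k)|\to0.$$

For a rarefaction wave, every $\xi$ is allowed. If $\omega\equiv0$, then (1.5) also gives diffusive mixing of wavenumbers at the level of the phase: $\Theta=\sqrt t\,P(x/\sqrt t)+O(t^{3/7})$, where the leading term is the self-similar solution of (1.2) with data $k_\pm x$.

I do not claim that the exponent $3/7$ is optimal, and the results do not describe the interior of a shock layer.

### Method

Jung and Zumbrun [JZ, §3] estimate a nonlocalized modulation pointwise by two devices. They subtract the exact linear solution $\bar u'h_{\pm\infty}$ that the data resemble near the point of observation, and they compare with an exact scalar heat flow.

We use a nonlinear version of this idea. At each point we subtract the exact wave train with matching phase *and wave vector*, and we compare with the exact flow of (1.2). This gives a comparison principle with error $t^{3/7}$ (§5). Since $3/7<1/2$, diffusive smoothing makes the errors summable over dyadic time scales (§6).

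We also use the inverse-modulated variables of [DSSS, JNRZ], an exponential substitution of Cole–Hopf type (compare [dR]), doubling of variables [CL], and the two-point maximum principle of Andrews and Clutterbuck [AC].

Throughout, $C$ and $\theta$ are positive constants depending only on the system and the wave, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Balls are written $\mathbb B(y,\rho)$. "Periodic" means a smooth $1$-periodic function of the first coordinate alone.

## 2. The scalar equation

Let $H$ and $B$ be smooth on $\mathbb R^d$ and bounded with all derivatives, with $B$ symmetric and $B\ge\theta I$. Consider
$$\varphi_t=H(\nabla\varphi)+B(\nabla\varphi):\nabla^2\varphi.\tag{2.1}$$
We use the following classical facts [LSU, Lie, GGIS]. Lipschitz data $\varphi_0$ have a unique global solution $\mathcal S_t\varphi_0$ that is uniformly Lipschitz in space. It is smooth for $t>0$, and the comparison principle holds. If $\|\nabla\varphi_0\|_{C^2}\le1$, then $|\nabla^2\varphi|\le C$ for all $t\ge0$.

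By comparison, $\mathcal S_t$ contracts sup-distances. By comparison with translates, it preserves the type of $\varphi-p\cdot y$ for every $p$.

If $\varphi_0-p\cdot y$ is $M$-Lipschitz and $\varphi^0$ is the viscosity solution for $B=0$, then
$$\|\varphi(t)-\varphi^0(t)\|_\infty\le CM\sqrt t.\tag{2.2}$$
This is the doubling argument of [CL]. At a maximum of $\pm(\varphi(y)-\varphi^0(y')-p\cdot(y-y'))-|y-y'|^2/2R$ one has $\pm\nabla^2\varphi\le I/R$. The error is therefore at most $M^2R/2+Ct/R$, and one optimizes in $R$.

**Lemma 4.** Let $\|\nabla\varphi_0\|_{C^2}\le1$ and $|p|\le1$, and let $\varphi_0-p\cdot y$ have type $(M,E)$ on $\mathbb B(y_0,\rho)$. Then $\mathcal S_t\varphi_0-p\cdot y$ has type $(M+CE/\sqrt t,\,C)$ on $\mathbb B(y_0,\rho-C_1t)$, for a constant $C_1\ge1$. If $\rho=\infty$, it has type $(M+CE/\sqrt t,\,0)$.

*Proof.* Put $w=\varphi-p\cdot y$ and
$$g(r,t)=Mr+E\operatorname{erf}\frac{r}{4\sqrt{\theta t}},\qquad\Pi(y,t)=2e^{\langle y-y_0\rangle-\rho+C_1t}.$$
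Then $g_t=4\theta g_{rr}$. It suffices to show
$$\Xi:=w(y,t)-w(y',t)-g(|y-y'|,t)-\Pi(y,t)-\Pi(y',t)\le0;$$
the last assertion then follows by letting $\rho\to\infty$.

The inequality holds on the diagonal and near spatial infinity. It holds as $t\downarrow0$, as one sees by projecting $y,y'$ onto the ball and using that $w$ is $2$-Lipschitz.

Suppose $\Xi$ has a positive maximum over a bounded time interval. At that point put $\Pi_*=\Pi(y)+\Pi(y')$ and
$$Z=\nabla^2(\varphi-\Pi)(y)-\nabla^2(\varphi+\Pi)(y').$$
Moving $y,y'$ together gives $|\nabla\varphi(y)-\nabla\varphi(y')|\le\Pi_*$ and $Z\le0$. Moving them in opposite directions along $\iota=(y-y')/|y-y'|$ gives $\iota\cdot Z\iota\le4g_{rr}$. Hence $B(\nabla\varphi(y)):Z\le\theta\operatorname{tr}Z\le g_t$. Since $\nabla^2\varphi$ is bounded, $0\le\Xi_t\le(C-C_1)\Pi_*$. This is impossible for large $C_1$. ∎

## 3. Phase and coordinates

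Work in the frame moving with velocity $c_0e_1$. Define $\gamma$ by adjoining an equation to (1.1):
$$\begin{aligned}u_t&=D\Delta u+c_0\partial_1u+f(u),\\ \gamma_t&=\Delta\gamma+\bar u'(x_1+\gamma)\cdot\big(u-\bar u(x_1+\gamma)\big),\qquad\gamma(0)=\gamma_0.\end{aligned}\tag{3.1}$$
The phase in Theorem 1 is $x_1+\gamma$, written in the original frame. Put
$$\mathcal R(t)=\|u-\bar u(x_1+\gamma)\|_\infty+\|\nabla\gamma\|_\infty.$$

**Lemma 5.** If $\mathcal R(s)$ is small, the solution exists on $[s,s+2]$, and there $\mathcal R(t)+\|\gamma(t)-\gamma(s)\|_\infty\le C\mathcal R(s)$. On $[s+1,s+2]$, the $C^j$ norms of $u-\bar u(x_1+\gamma)$ and $\nabla\gamma$ are at most $C_j\mathcal R(s)$, for every $j$.

*Proof.* Fix $x_0$ and put $h=\gamma(x_0,s)$. The pair $(\bar u(x_1+h),h)$ is a stationary solution of (3.1). At time $s$ it differs from $(u,\gamma)$ by at most $C\mathcal R(s)e^{|x-x_0|}$.

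While $u$ stays bounded, the nonlinearities are uniformly Lipschitz. Duhamel's formula and Gronwall's inequality in the weighted sup norm then propagate this bound to $[s,s+2]$, and give the same bound for $\nabla\gamma$. Evaluating at $x_0$, which is arbitrary, proves the first claim and keeps $u$ bounded. Interior parabolic estimates for the difference give the second claim. ∎

Introduce new coordinates and unknowns $U=(\psi,v)$ by
$$y=x+\gamma(x,t)e_1,\qquad\psi(y,t)=\gamma(x,t),\qquad v(y,t)=u(x,t)-\bar u(y_1).$$
Thus $x=y-\psi e_1$. For small gradients, the correspondence $\gamma\leftrightarrow\psi$ changes sup-distances by at most a factor $2$, and sends type $(M,E)$ to type $(2M,E)$.

The old derivatives become $\nabla+\frac{\nabla\psi}{1-\partial_1\psi}\partial_1$ and $\partial_t+\frac{\psi_t}{1-\partial_1\psi}\partial_1$. So (3.1) takes the form
$$U_t=F(y_1,\mathcal DU),\qquad\mathcal DU:=(v,\nabla U,\nabla^2U).\tag{3.2}$$
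Here $F$ is smooth near $\mathcal DU=0$, periodic in $y_1$, and $F(y_1,0)=0$. The equation is invariant under adding constant multiples of $\mathbf e=(1,0)$.

Call a smooth solution of (3.2) an **$\alpha$-solution** if $\|\mathcal DU(t)\|_{C^{d+2}}\le\alpha$ and all derivatives of $\mathcal DU$ are bounded. The small number $\alpha$ is fixed in §6. Constants before that point do not depend on it.

Let $\mathcal L$ be the linearization of (3.2) at $0$, acting on $W=(w,v)$, and let $S(t)=e^{t\mathcal L}$. In the variables $w$ and $V=v+\bar u'w$, the linearized system is
$$w_t=(\Delta-|\bar u'|^2)w+\bar u'\cdot V,\qquad V_t=LV.\tag{3.3}$$
Since $\bar u'\not\equiv0$, the self-adjoint Bloch operators of $\Delta-|\bar u'|^2$ are at most $-\theta(1+|\xi|^2)$. The system is triangular, so $\mathcal L$ satisfies (S), with kernel spanned by $\mathbf e$.

**Exact solutions.** For small $p\in\mathbb R^d$, equation (3.2) has solutions
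$$U_p=(p\cdot y+H(p)t)\mathbf e+V_p(y_1),\qquad U_0=0,$$
smooth in $p$, where $V_p$ is periodic and its first component has mean zero. This follows from the implicit function theorem. Indeed, simplicity of the zero eigenvalue makes $(H,V)\mapsto\mathcal L(0)V-H\mathbf e$ invertible under this normalization.

Let $\mathcal L_p$ be the linearization at $U_p$. It annihilates $\mathbf e$, and $\mathcal L_p(\zeta)$ has a simple eigenvalue
$$\lambda_p(\zeta)=c(p)\cdot\zeta+\zeta\cdot B(p)\zeta+O(|\zeta|^3).$$
The coefficients are real and smooth in $p$, and $B(p)\ge\theta I$ by (S) and continuity. Extend $H$ and $B$ from a neighborhood of $0$ so that §2 applies.

**Equation (2.1) is (1.2) in the new coordinates.** Given a solution $\varphi$ of (2.1) with small gradient, define $\Theta$ in the original frame by $\Theta(y+(c_0t-\varphi)e_1,t)=y_1$. Put $p=\nabla\varphi$, $\mathcal J=I-e_1p^\top$ and $k=\nabla\Theta$. Differentiation gives
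$$\mathcal J^\top k=e_1,\qquad\mathcal J^\top\nabla^2\Theta\,\mathcal J=k_1\nabla^2\varphi,\qquad\Theta_t=k_1(\varphi_t-c_0).$$
Therefore
$$\Theta_t+k_1(c_0-H(p))=\mathcal JB(p)\mathcal J^\top:\nabla^2\Theta.$$
In the original variables, $U_p$ is the wave train with wave vector $k$ and frequency $\omega(k)=k_1(c_0-H(p))$. A critical Bloch mode of $\mathcal L_p$ with exponent $\zeta$ becomes a critical Bloch mode of that wave train with exponent $\mathcal J^{-\top}\zeta$, and its eigenvalue changes by a term linear in $\zeta$. Hence $\mathcal JB(p)\mathcal J^\top=\mathcal B(k)$.

## 4. Local estimates

Define
$$\varrho(y)=\pi^{-d}\prod_i\operatorname{sech}y_i,\qquad\Gamma_t(y)=t^{-d/2}\varrho\Big(\frac{y+c(0)t}{\sqrt t}\Big),\qquad G[W]=\big(\varrho*|\mathcal DW|^2\big)^{1/2}.$$
The probability density $\varrho$ is comparable to $\prod_i e^{-|y_i|}$, so it satisfies a Poincaré inequality.

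### 4.1 A scalar identity

Let $\chi\in C_c^\infty$ be an even mollifier convolved twice with the uniform measure on the segment $[-\frac12,\frac12]e_1$. If $r$ is periodic with mean $\bar r$, then
$$\chi*r=\bar r,\qquad\chi*(y_jr)=\bar r\,y_j+\text{const}.\tag{4.1}$$
Write $\bar\psi=\chi*\psi$. For a polynomial $r(\zeta)=\sum_a\zeta^ar_a(y_1)$ with periodic vector coefficients, put
$$\mathcal M_r[W]=\sum_a\partial^a\chi*(r_a\cdot W).$$
Any such operator that annihilates $\mathbf e$ is bounded pointwise by $CG[W]$: subtract a multiple of $\mathbf e$ and apply Poincaré's inequality on a ball.

Let $q$ be the second-order Taylor polynomial at $\zeta=0$ of the critical eigenfunction of the transpose $\mathcal L_p(\zeta)^\top$, normalized by $\int_0^1q\cdot\mathbf e=1$. Set $m_p=\mathcal M_q$, so that $m_p[\mathbf e]=1$. The polynomial
$$r=\mathcal L_p(\zeta)^\top q-\big(c(p)\cdot\zeta+\zeta\cdot B(p)\zeta\big)q$$
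contains only terms of degree at least three. Write $\chi(x-y)$ as a superposition of the functions $e^{\zeta\cdot(x-y)}$, $\zeta\in i\mathbb R^d$, and integrate by parts. This gives
$$m_p[\mathcal L_pW]=\big(c(p)\cdot\nabla+B(p):\nabla^2\big)m_p[W]+\nabla^2:X_p[W].\tag{4.2}$$
Here $\mathcal M_r=\nabla^2:X_p$, and $X_p$ is a symmetric matrix of operators of the same kind. Every term of $X_p$ carries at least one derivative, so $X_p[\mathbf e]=0$.

The function $W=\partial_{p_j}U_p$ solves $W_t=\mathcal L_pW$. By (4.1),
$$m_p[\partial_{p_j}U_p]=y_j+t\,\partial_jH(p)+\text{const},\qquad\nabla X_p[\partial_{p_j}U_p]=0.\tag{4.3}$$
Thus (4.2) implies $c(p)=\nabla H(p)$.

Let $\Phi(\zeta)$ be the critical eigenfunction of $\mathcal L(\zeta)$, with $\Phi(0)=\mathbf e$. Put $W_j=y_j\mathbf e+\partial_{\zeta_j}\Phi(0)$, so that $\mathcal DW_j$ is periodic. Define
$$b[W]=\Big(\mathcal DW-\sum_j\partial_jm_0[W]\,\mathcal DW_j,\ \ \nabla X_0[W]\Big).$$
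This measures the failure of $W$ to be an infinitesimal change of phase and wave vector: by (4.1), $b$ annihilates $\mathbf e$ and every $W_j$. We have $\varrho*|b[W]|^2\le CG[W]^2$. Smoothness in $p$ gives
$$\begin{aligned}|\mathcal DW|&\le C|\nabla m_p[W]|+|b[W]|+C|p|\,G[W],\\|\nabla X_p[W]|&\le|b[W]|+C|p|\,G[W].\end{aligned}\tag{4.4}$$

### 4.2 The linear flow

**Lemma 6.** For all sufficiently large $t$ and all smooth $W$ of polynomial growth,
$$|\mathcal DS(t)W|^2+t\,|b[S(t)W]|^2\le\frac Ct\inf_{h\in\mathbb R}\Gamma_t*|W-h\mathbf e|^2\le C\,\Gamma_t*|\mathcal DW|^2$$
at every point.

*Proof.* The second inequality is Poincaré's. As in [JZ], we may subtract the stationary solution $h\mathbf e$, which does not change the left side. It therefore suffices to prove the first inequality with $h=0$.

Let $\mathcal O_1=\mathcal D$ and $\mathcal O_2=b$. Since $e^{\zeta\cdot y}\Phi(\zeta)=\mathbf e+\sum_j\zeta_jW_j+O(|\zeta|^2)$ locally in $C^2$, we have $\|\mathcal O_j(\zeta)\Phi(\zeta)\|_\infty\le C|\zeta|^j$. For $\zeta=\nu+i\xi$ with $|\nu|\le\sqrt{d/t}$, we claim
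$$\|\mathcal O_j(\zeta)e^{t\mathcal L(\zeta)}\|_{L^2(0,1)\to L^\infty}\le Ce^{tc(0)\cdot\nu}\big(|\zeta|^j+e^{-\theta t}\big)e^{-\theta|\xi|^2t}.\tag{4.5}$$
There are three frequency ranges.

* For small $\xi$, split off the critical eigenprojection and use $\operatorname{Re}\lambda_0(\zeta)\le c(0)\cdot\nu+C|\nu|^2-\theta|\xi|^2$. The complementary part decays exponentially in $L^2$.
* For $\xi$ in a compact set away from $0$, uniform exponential decay follows from (S) and perturbation theory for analytic semigroups.
* For large $\xi$, the energy estimate for (3.3) gives decay like $e^{-\theta|\xi|^2t}$.

For the exponentially decaying parts, one unit of time gives smoothing from $L^2$ to $C^2$, at a cost polynomial in $|\xi|$. That cost and the factor $e^{-tc(0)\cdot\nu}\le e^{C\sqrt t}$ are absorbed by decreasing $\theta$. This proves (4.5).

Apply the Bloch representation to $e^{-\nu\cdot y}W$. Cauchy–Schwarz in $\xi$ and Plancherel's identity give
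$$|\mathcal O_jS(t)W(y)|^2\le Ct^{-j-d/2}\int e^{2\nu\cdot(y+c(0)t-y')}|W(y')|^2\,dy'.$$
Split $W$ into its restrictions to the $2^d$ orthants centered at $y+c(0)t$. On each orthant choose $\nu_i=\pm1/(2\sqrt t)$ so that the weight decays. Summing proves the lemma. ∎

### 4.3 Bounded time intervals

**Lemma 7.** Let $U$ be an $\alpha$-solution and $W=U-U_p$, with $\alpha$ and $p$ small. For $0\le s\le T$, pointwise in $y$,
$$G[W(t+s)]\le C_TG[W(t)],\tag{4.6}$$
$$G[W(t+s)-S(s)W(t)]\le C_T(\alpha+|p|)\,G[W(t)],\tag{4.7}$$
$$|\mathcal DW(t+1)|\le CG[W(t)].\tag{4.8}$$

*Proof.* We have $W_t=\mathcal LW+\mathsf A\,\mathcal DW$ with $\|\mathsf A\|_{C^{d+2}}\le C(\alpha+|p|)$. Let $\|\cdot\|_j$ be the $H^j$ norm with weight $\varrho(\cdot-y)$, taken in the variables of (3.3). After subtracting a constant multiple of $\mathbf e$, Poincaré's inequality gives $\|W(t)\|_2\le CG[W(t)](y)$.

For $Z_t=\mathcal LZ+g$ and $j\ge1$, integration by parts gives
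$$\tfrac{d}{dt}\|Z\|_j^2+\theta\|Z\|_{j+1}^2\le C_j\|Z\|_j^2+C_j\|g\|_{j-1}^2.$$
For $Z=W$ and $j\le d+3$, the last term is absorbed on the left. The case $j=2$ gives (4.6), and also bounds the time integral of $\|W\|_3^2$. Applying the same case to $Z=W(t+s)-S(s)W(t)$ then gives (4.7). The cases $j=3,\dots,d+3$, used successively with time cutoffs, bound $\|W(t+1)\|_{d+3}$. Sobolev embedding gives (4.8). ∎

## 5. An approximate comparison principle

**Proposition 8.** There are $T_0$ and $C$ such that the following holds for small $\alpha$. Let $U$ be an $\alpha$-solution on $[s,s+\tau+T_0]$, let $|p_0|\le\alpha$, and suppose $G[U-U_{p_0}]\le\epsilon$ throughout. Then
$$\|\bar\psi(s+\tau)-\mathcal S_\tau\bar\psi(s)\|_\infty\le C\epsilon(1+\tau)^{3/7}.$$

We may assume $0<\epsilon\le C\alpha$. After multiplying $\epsilon$ by a constant, we may also assume $|\nabla\bar\psi-p_0|\le\epsilon$. The main step is to construct a smoothed phase that satisfies a scalar differential inequality.

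**Lemma 9.** For each $\ell\ge1$ there is a smooth function $\Psi(y,t;p)$, defined for $s\le t\le s+\tau$ and $|p-p_0|\le4\epsilon$, with the following properties.

(a) $|\Psi-\bar\psi|\le C\epsilon\ell$ and $|\partial_p\Psi|\le C\ell$.

(b) Suppose that at some $(y,t;p)$,
$$\Psi(y+x,t;p)\le\Psi(y,t;p)+p\cdot x+\epsilon\quad\text{for all }|x|\le\ell.\tag{5.1}$$
Then at that point $|\nabla^2\Psi|\le C\epsilon\ell^{-2}$, and
$$\Psi_t\le H(p)+\nabla H(p)\cdot(\nabla\Psi-p)+B(p):\nabla^2\Psi+\frac C\epsilon|\nabla\Psi-p|^2+C\epsilon\ell^{-4}.\tag{5.2}$$

*Proof.* We choose large constants $\Lambda,T_0$ and then small constants $\mu,\kappa,\alpha$, in that order. In Steps 1–3, $C$ is independent of all five, and $C'$ may depend on $\Lambda$ and $T_0$ only.

**Step 1: an exponential identity.** Put
$$K=\kappa/\epsilon,\qquad W=K(U-U_p),\qquad h=m_p[W].$$
Abbreviate $G=G[W]$, $X=X_p[W]$, $c=c(p)$, $B=B(p)$, and let $\mathcal P=\partial_t-c\cdot\nabla-B:\nabla^2$. Then $G\le C\kappa$.

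Taylor's formula gives $|W_t-\mathcal L_pW|\le CK^{-1}|\mathcal DW|^2$. By (4.2),
$$\mathcal Ph=\nabla^2:X+\mathcal N,\qquad|\mathcal N|\le CK^{-1}G^2,\qquad|\nabla h|+|h_t|+|X|\le CG.$$
Define
$$Y(y,t)=\int_t^{t+T_0}\big(\varrho*|b[W(t')]|^2\big)(y)\,dt',\qquad z=e^h(1+\Lambda Y).$$
By (4.6), $Y+|\nabla Y|\le C'G^2$. In particular $e^h\le z\le2e^h$ for small $\kappa$. The product rule gives
$$\mathcal Pz=\nabla^2:(e^hX)+\operatorname{div}(e^hZ)+e^hQ,\tag{5.3}$$
where
$$Z=-X\nabla h-\Lambda(cY+B\nabla Y+YB\nabla h),\qquad|Z|\le C'G^2,$$
$$Q=-\nabla h\cdot B\nabla h-\nabla h\cdot\operatorname{div}X+\Lambda Y_t+\mathcal N+\Lambda h_tY.$$

**Step 2: $Q$ is negative on average.** By (4.4) and Young's inequality, there are fixed $\theta_1,C_0>0$ such that
$$-\nabla h\cdot B\nabla h-\nabla h\cdot\operatorname{div}X\le-4\theta_1|\mathcal DW|^2+C_0|b[W]|^2+C\alpha^2G^2.$$
Set $\Lambda=2C_0$. Lemma 6 and (4.7) give
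$$Y_t\le-\varrho*|b[W]|^2+CT_0^{-1}\,\Gamma_{T_0}*G^2+C'\alpha^2G^2.$$
Also $|\mathcal N|+\Lambda|h_t|Y\le C'(\alpha/\kappa+\kappa)G^2$.

Let $\Omega>0$ be an integrable weight with $|\nabla\log\Omega|\le(\sqrt d+1)\mu$. If $\mu$ is small in terms of $T_0$, then
$$\tfrac12\int\Omega g\le\int\Omega\,(\Gamma*g)\le2\int\Omega g\qquad\text{for }g\ge0,\ \Gamma\in\{\varrho,\Gamma_{T_0}\}.$$
After integration against $\Omega$, the two terms of $Q$ containing $b[W]$ therefore have nonpositive sum. We obtain
$$\int\Omega Q\le\Big(-2\theta_1+\frac{C\Lambda}{T_0}+C'\big(\alpha^2+\kappa+\tfrac\alpha\kappa\big)\Big)\int\Omega G^2\le-\theta_1\int\Omega G^2,\tag{5.4}$$
by the stated order of choices.

**Step 3: averaging at scale $\ell$.** Let $\beta_\ell$ be the probability density proportional to $(1-|y|^2/\ell^2)_+^4$. Put
$$\varrho_\mu(y)=\mu^d\varrho(\mu y),\qquad\eta=\beta_\ell*\varrho_\mu,\qquad A=\eta*z,\qquad A^*(y)=\sup_{\mathbb B(y,\ell)}A.$$
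We have $|\nabla\eta|\le\sqrt d\,\mu\eta$. Take $\kappa$ so small that $|\nabla h|\le\mu/2$. Then $\Omega=\eta(y-\cdot)e^h$ is admissible in (5.4). Convolving (5.3) with $\eta$, and taking $\mu$ so small that $C'\mu\le\theta_1/2$, gives
$$\mathcal PA\le-\tfrac{\theta_1}2\,\eta*(e^hG^2)+C|\nabla^2\eta|*(e^hG)\le C\,\frac{|\nabla^2\eta|^2}{\eta}*z.$$

Let $I_\ell=\ell^{-d}\mathbf 1_{\mathbb B(0,\ell)}$. By scaling,
$$|\nabla^2\beta_\ell|^2\le C\ell^{-4}\beta_\ell I_\ell,\qquad|\nabla^j\beta_\ell|\le C\ell^{-j}I_\ell\ \ (j=1,2),\qquad I_\ell\le C\,I_\ell*\beta_\ell.$$
The first bound and Cauchy–Schwarz give $|\nabla^2\eta|^2/\eta\le C\ell^{-4}I_\ell*\varrho_\mu$. The third gives $I_\ell*\varrho_\mu*z\le CA^*$. Hence
$$\mathcal PA\le C\ell^{-4}A^*,\qquad|\nabla^jA|\le C\ell^{-j}A^*\quad(j=1,2).\tag{5.5}$$

**Step 4: the function $\Psi$.** The constants $\Lambda,T_0,\mu,\kappa$ are now fixed, and $C$ may depend on them. Define
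$$\Psi=p\cdot y+H(p)t+K^{-1}\log A.$$
Condition (5.1) implies $A^*\le e^\kappa A$ at the point in question. Moreover,
$$\frac{\mathcal PA}{KA}=\Psi_t-H(p)-c\cdot(\nabla\Psi-p)-B:\nabla^2\Psi-K(\nabla\Psi-p)\cdot B(\nabla\Psi-p).$$
Since $c=\nabla H(p)$, part (b) follows from (5.5).

For (a), put $\Upsilon=p\cdot y+H(p)t+K^{-1}\log z$, so that
$$\Psi(y)=K^{-1}\log\int\eta(x)\,e^{K(p\cdot x+\Upsilon(y-x))}\,dx.\tag{5.6}$$
The operators $(w,v)\mapsto m_p[(w,v)]-\chi*w$ and $\partial_pm_p$ annihilate $\mathbf e$. Together with (4.3) and $|\partial_pY|\le CK$, this yields
$$|\Upsilon-\bar\psi|\le C\epsilon,\qquad|\partial_p\Upsilon|\le C.$$

Now $z$ is comparable to $e^h$, the function $h$ is $\mu/2$-Lipschitz, and $\varrho_\mu\le Ce^{-\mu|y|}$. Also, $\eta$ is an average of translates of $\varrho_\mu$ by vectors of length at most $\ell$. It follows that $|\log A-\log z|\le C\ell$, and that the probability density proportional to $\eta(x)z(y-x)$ has first absolute moment at most $\ell+C$. The first fact gives $|\Psi-\Upsilon|\le C\epsilon\ell$. The second gives $|\partial_p\Psi|\le C\ell$, on differentiating (5.6). ∎

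*Proof of Proposition 8.* Let $\varphi(t)=\mathcal S_{t-s}\bar\psi(s)$, so that $|\nabla\varphi-p_0|\le\epsilon$. Take $\ell$ larger than a fixed constant, and put $R=\ell^3$. For $|r|\le4R$ and $\sigma,\delta>0$, define
$$\Xi(y,r,t)=\Psi\Big(y,t;p_0+\frac{\epsilon r}R\Big)-\varphi(y-r,t)-p_0\cdot r-\frac{\epsilon|r|^2}{2R}-\sigma(t-s)-\delta\langle y\rangle.$$
Since $\bar\psi-\varphi$ is bounded on $\mathbb R^d\times[s,s+\tau]$, the maximum of $\Xi$ is attained. For $|r|\ge3R$, part (a) of Lemma 9 gives
$$\Xi(y,r,t)-\Xi(y,0,t)\le\epsilon|r|\big(C\ell/R+1-\tfrac32\big)<0.$$
So $|r|<3R$ at the maximum.

Suppose the maximum occurs at a time $t>s$. Write $p=p_0+\epsilon r/R$ and $\tilde p=\nabla\varphi(y-r,t)$. Differentiating in $r$ gives
$$|\tilde p-p|=\frac\epsilon R|\partial_p\Psi|\le C\epsilon\ell^{-2}.$$
The conditions in $y$ and $t$ give
$$|\nabla\Psi-\tilde p|\le\delta,\qquad\nabla^2\Psi\le\nabla^2\varphi+\delta I,\qquad\Psi_t\ge\varphi_t+\sigma.$$
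Compare with the point $(y+x,r+x,t)$, where $|x|\le\ell$, and use (a) again. This gives
$$\Psi(y+x,t;p)-\Psi(y,t;p)-p\cdot x\le C\epsilon\ell^2/R+\delta\ell\le\epsilon$$
for small $\delta$. Thus (5.1) holds. Subtracting (2.1) from (5.2), we obtain
$$\sigma\le\frac C\epsilon|\tilde p-p|^2+C|\tilde p-p|\,|\nabla^2\Psi|+C\epsilon\ell^{-4}+O(\delta)\le C_2\epsilon\ell^{-4}+O(\delta).$$

Choose $\sigma=2C_2\epsilon\ell^{-4}$. For small $\delta$, the maximum must then occur at $t=s$, where $\Xi\le C\epsilon R$. Set $r=0$, let $\delta\to0$, and use (a):
$$\bar\psi(s+\tau)-\varphi(s+\tau)\le C\epsilon(\ell^3+\tau\ell^{-4}).$$
Taking $\ell$ to be a large fixed multiple of $(1+\tau)^{1/7}$ proves the upper bound.

For the lower bound, take $K=-\kappa/\epsilon$ in Lemma 9. Steps 1–3 and part (a) are unchanged, with $|K|$ in the estimates. In (5.1) and (5.2), the inequalities and the signs of the error terms reverse. The argument just given then applies to $-\Psi(y,t;-p)$ and $-\varphi$, with $-p_0$, $-H(-p)$ and $B(-p)$ in place of $p_0$, $H(p)$ and $B(p)$. ∎

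## 6. The a priori estimate

**Proposition 10.** There are $\alpha,C>0$ with the following property. Let $U$ be an $\alpha$-solution on $[0,t_*]$, let $|p_0|\le\alpha$, and put
$$N(t)=\sup_yG[U-U_{p_0}](y,t).$$
If $\bar\psi(0)-p_0\cdot y$ has type $(M,E)$ with $E\ge N(0)$, then
$$N(t)\le C\vartheta(t),\qquad\vartheta(t):=M+E(1+t)^{-1/2}.$$

*Proof.* We may assume $E>0$. Let $\mathcal A=\sup_{[0,t_*]}N/\vartheta$, which is finite, and let $T\ge T_0$ be large. For $t\le8T$, (4.6) gives $N(t)\le C_TE$, and hence $N(t)\le C_T\vartheta(t)$.

Fix $t>8T$. Choose $J$ with $t/4<2^JT\le t/2$, and put $s_j=t-2^jT$ for $0\le j\le J$. We follow the type of $\bar\psi-p_0\cdot y$, first through time steps of increasing length and then through steps of decreasing length.

**From $0$ to $s_J$.** Apply Proposition 8 on $[0,T]$, $[T,2T]$, $[2T,4T]$, and so on, stopping at $s_J$. The scalar flow preserves types. So the type at time $s_J$ is $(M_J,E_J)$, with $M_J=M$ and
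$$\begin{aligned}E_J&\le C_TE+C\mathcal A\sum_{i\ge0,\ 2^iT\le t}\vartheta(2^iT)(2^iT)^{3/7}\\&\le C_TE+C\mathcal A\big(Mt^{3/7}+ET^{-1/14}\big)\\&\le\big(C_T+C\mathcal AT^{-1/14}\big)\vartheta(t)\sqrt t.\end{aligned}$$

**From $s_J$ to $s_0=t-T$.** On $[s_J,t]$ we have $N\le2\mathcal A\vartheta(t)$. The step from $s_{j+1}$ to $s_j$ has length $2^jT$. By Lemma 4 and Proposition 8, it produces the type
$$M_j=M_{j+1}+CE_{j+1}(2^jT)^{-1/2},\qquad E_j=C\mathcal A\vartheta(t)(2^jT)^{3/7}.\tag{6.1}$$
The extra time $T_0$ required by Proposition 8 is available because $s_0+T_0\le t$. Summing the geometric series gives
$$M_0+E_0T^{-1/2}\le\big(C_T+C\mathcal AT^{-1/14}\big)\vartheta(t).\tag{6.2}$$

**From $t-T$ to $t$.** Let $W=(U-U_{p_0})(s_0)$, with first component $w$. Then $\chi*w$ has type $(M_0,E_0)$. By Poincaré's inequality, $W-(\chi*w)\mathbf e$ has $L^2$ norm at most $CN(s_0)$ on each unit cube. Hence
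$$\inf_h\Gamma_T*|W-h\mathbf e|^2\le C\big(M_0^2T+E_0^2+N(s_0)^2\big).$$
Lemma 6, (4.7) and (6.2) now give
$$N(t)\le\big(C_T+C\mathcal AT^{-1/14}+C_T\alpha\mathcal A\big)\vartheta(t).$$
Choose $T$ so that $CT^{-1/14}\le\frac14$, and then $\alpha$ so that $C_T\alpha\le\frac14$. Taking the supremum over $t$ yields $\mathcal A\le C_T+\mathcal A/2$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

By Lemma 5, $\mathcal R\le C\varepsilon_0$ on $[0,2]$. Moreover $\|\mathcal DU(1)\|_\infty\le C\varepsilon_0$, and $\bar\psi(1)$ has type $(2M,E+C\varepsilon_0)$.

Suppose the solution exists and satisfies $\mathcal R\le C_3\varepsilon_0$ on $[0,j]$, for an integer $j\ge2$. If $C_3\varepsilon_*$ is small, Lemma 5 shows that $U$ is an $\alpha$-solution on $[1,j+1]$. Apply Proposition 10 with $p_0=0$, followed by (4.8) and $\mathcal R\le C\|\mathcal DU\|_\infty$. This proves (1.4) on $[0,j+1]$, with a constant independent of $C_3$ and $j$.

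Taking $(M,E)=(\varepsilon_0,0)$ and $C_3$ large closes the induction. Thus the solution is global, and (1.4) holds for every type of $\gamma_0$.

Next let $\varphi(t)=\mathcal S_t\psi(0)$, which corresponds to $\Theta^{\rm D}$ by §3. Lemma 5, (2.2) and $H(0)=0$ give $\|\psi(t)-\varphi(t)\|_\infty\le C\varepsilon_0$ for $t\le1$. Also $\|\psi-\bar\psi\|_\infty\le C\varepsilon_0$ at all times. For $t\ge1$, apply Proposition 8 on dyadic intervals and use that $\mathcal S_t$ is a contraction:
$$\|\psi(t)-\varphi(t)\|_\infty\le C\varepsilon_0+C\sum_{1\le2^i\le t}\big(M+(E+\varepsilon_0)2^{-i/2}\big)2^{3i/7}.$$
This proves (1.5). Finally, (1.6) follows from (1.5) with $(M,E)=(\varepsilon_0,0)$, together with (2.2) applied to (1.2). ∎

### Proof of Theorem 3

**A reference solution.** Let $\Theta^\sharp$ solve (1.2) with smooth data whose derivative is monotone and equals $k_\pm$ for $\pm x\ge1$. These data differ from $\Theta_0$ by a bounded function. By (1.5) and contraction,
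$$\|\Theta(t)-\Theta^\sharp(t)\|_\infty=O(t^{3/7})\qquad(t\to\infty).\tag{7.1}$$

The derivative $k^\sharp=\Theta^\sharp_x$ solves $k_t+\omega(k)_x=(\mathcal B(k)k_x)_x$. It therefore stays monotone and between $k_-$ and $k_+$. By (2.2), $t^{-1}\Theta^\sharp(t\,\cdot,t)$ converges uniformly to the viscosity solution of (1.3) with data $k_\pm x$, evaluated at time $1$. By the classical one-dimensional correspondence between viscosity and entropy solutions, the derivative of this limit is $k_*$.

Monotonicity now gives the following. For each $M>0$ there is a neighborhood of $\xi$ in $[-\infty,\infty]$ on which $|k^\sharp(t\,\cdot,t)-k|\le M$ for all large $t$.

Put $p=1-1/k$ and $y_j=\Theta(x_j,t_j)$. Then $|p|\le\alpha$ when $\varepsilon_*$ is small. In the coordinates of §3, $\Theta^\sharp$ corresponds to a function with derivative $1-1/k^\sharp$. Hence, by (7.1), for each $M>0$ there is $\rho\in(0,\frac12)$ such that, for large $j$ and all $s\in[(1-\rho)t_j,t_j]$,
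$$\bar\psi(s)-py\quad\text{has type }\big(M,O(t_j^{3/7})\big)\text{ on }\mathbb B(y_j,\rho t_j).$$

**Descent to bounded scales.** Fix $T\ge1$. For large $j$, choose $J$ with $\rho t_j/(4C_1)<2^JT\le\rho t_j/(2C_1)$. Repeat the iteration (6.1) from time $t_j-2^JT$ to time $t_j-T$, now using the local form of Lemma 4. By Proposition 8 with $p_0=0$, a step of length $\tau$ has error at most $C\tau^{3/7}$. The radius of the ball shrinks by at most $\rho t_j/2$ in total. Thus $\bar\psi(t_j-T)-py$ has type
$$\big(M+o(1)+CT^{-1/14},\ CT^{3/7}\big)\quad\text{on }\mathbb B(y_j,\rho t_j/2)\tag{7.2}$$
as $j\to\infty$. Here $C$ is independent of $M$, $\rho$ and $T$.

**Rigidity of the limit.** By Lemma 5, every subsequence of
$$U(\,\cdot+\lfloor y_j\rfloor,\ \cdot+t_j)-\psi(y_j,t_j)\mathbf e$$
has a further subsequence converging in $C^\infty_{\rm loc}$ to an $\alpha$-solution $U^\infty$ on $(-\infty,0]$. Let $j\to\infty$ and then $M\to0$ in (7.2). For every $T\ge1$, the function $\bar\psi^\infty(-T)-py$ has type $(CT^{-1/14},CT^{3/7})$ on the whole line.

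Proposition 10 on $[-T,0]$, with $p_0=p$, gives
$$\sup_yG[U^\infty-U_p](y,0)\le CT^{-1/14}.$$
Letting $T\to\infty$ shows that $U^\infty(0)-U_p(0)$ is a constant multiple of $\mathbf e$. In the original variables, every subsequential local limit of $u(x_j+\cdot,t_j)$ is therefore a translate of the wave train with wavenumber $k$. This is the assertion. ∎
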